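# A Hilton–Milner theorem for the Complete Intersection Theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Complete Intersection Theorem of Ahlswede and Khachatrian says that the largest $t$-intersecting families of $k$-subsets of an $n$-set are Frankl families. We determine, for all $n,k,t$, the largest $t$-intersecting families that lie in no Frankl family. This gives the second largest size of a maximal $t$-intersecting family for all parameters. We also prove the $t$-intersecting Han–Kohayakawa theorem for all $n$ and all $k\ge t+4$, which answers a question of Wen and Lv.

## 1. Introduction

A family of $k$-subsets of $[n]$ is *$t$-intersecting* if any two of its members share at least $t$ points. Throughout,
$$d=k-t,\qquad s=n-2k+t,\qquad\text{so that } n=s+t+2d.$$
For an index $0\le r\le d$ we always write $q=d-r$.

**We assume $d,s,t\ge2$.** Our problem is trivial if $s\le0$, if $d\le1$, or if $s=t=1$. The remaining cases with $t=1$ or $s=1$ are the Hilton–Milner theorem [12], applied to the family or to its complements.

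For a set $C$ of size $t+2r$, the *Frankl family* with centre $C$ is
$$\mathcal F(C)=\Big\{F\in\tbinom{[n]}k:|F\cap C|\ge t+r\Big\}.$$
Put $\mathcal F_r=\mathcal F([t+2r])$ and $f_r=|\mathcal F_r|$. Ahlswede and Khachatrian [2] proved that every largest $t$-intersecting family is a Frankl family. The difference $f_{r+1}-f_r$ has the sign of $\theta-r-1$, where
$$\theta=\frac{(d+1)(t-1)}{s+t-2}.$$
In particular, the star $\mathcal F_0$ is optimal exactly when $\theta\le1$, that is, when $n\ge(t+1)(k-t+1)$.

### Previous results

Hilton and Milner [12], Frankl [6], and finally Ahlswede and Khachatrian [1] determined the largest $t$-intersecting families not contained in a star. This is an exact stability theorem when $\theta<1$. When $\theta\ge1$ it gives no stability, since a maximum family is then itself not contained in a star.

Approximate stability was proved by Friedgut [10] and by Ellis, Keller and Lifshitz [4, 5]. The theorem in [5] reaches beyond the range of stars. It requires $t$ to be fixed and $k/n$ to be bounded away from $0$ and $1/2$, and it is sharp up to constant factors. To my knowledge, no exact stability theorem was known for $\theta\ge1$. For Kleitman's non-uniform diameter theorem, one was proved by Frankl [7].

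The next step after the Hilton–Milner theorem was settled for $t=1$ by Han and Kohayakawa [11]. For $t\ge2$ the expected extremal family is
$$\begin{aligned}\mathcal K={}&\{F\supseteq[t]:F\cap[t+1,k]\ne\emptyset\text{ or }\{k+1,k+2\}\subseteq F\}\\&\cup\{([k]\setminus\{x\})\cup\{y\}:x\in[t],\ y\in\{k+1,k+2\}\},\end{aligned}$$
of size
$$\kappa=\binom{n-t}d-\binom{n-k-1}d-\binom{n-k-2}{d-1}+2t.$$
Following [3, 8], Wen and Lv [16] proved that $\mathcal K$ is extremal when $k\ge t+4$ and $n\ge t+6\max\{(t+2)^2,k(k-t)\}$. They proved the approximate bound $(1+\varepsilon)\kappa$ for $k\ge(1+\delta)t$ and $n\ge C_{\delta,\varepsilon}\,tk\log k$. They asked whether the exact bound holds for $n\ge Ckt$ [16, Problem 2].

### New results

Let $A_r=[t+r-1]\cup[t+2r+1,k+r+1]$. This $k$-set is not in $\mathcal F_r$, and exactly
$$D_r=\binom{t+r-1}r\binom{s+q-1}q$$
members of $\mathcal F_r$ meet it in fewer than $t$ points. Define $\mathcal H_r$ by deleting these members from $\mathcal F_r$ and adding

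- the set $A_r$, if $0<r<d$;
- the $t$ sets $[k+1]\setminus\{x\}$ with $x\in[t]$, if $r=0$;
- the $s$ sets $[k-1]\cup\{y\}$ with $y>k+d$, if $r=d$.

Thus $h_r:=|\mathcal H_r|$ equals $f_r-D_r$ plus $1$, $t$ or $s$, respectively. The family $\mathcal H_0$ is the Hilton–Milner–Frankl family.

**Theorem 1.** If $\mathcal G\subseteq\binom{[n]}k$ is $t$-intersecting and is contained in no Frankl family, then
$$|\mathcal G|\le\max_{0\le r\le d}h_r.$$
The bound is attained, and the extremal families are exactly the copies of the largest $\mathcal H_r$.

**Corollary 2.** Let $I$ be the set of indices maximizing $f_r$. The largest size of a $t$-intersecting family not contained in a maximum one is
$$\max\big(\{h_r:r\in I\}\cup\{f_r:r\notin I\}\big).$$
If $r<\theta<r+1$, this is $\max\{f_{r-1},h_r,f_{r+1}\}$, where $f_{-1}=f_{d+1}=0$.

The case $r=0$ is the main case of [1].

**Theorem 3.** Let $k\ge t+4$. If $\mathcal G\subseteq\binom{[n]}k$ is $t$-intersecting and is contained in no copy of $\mathcal F_0$, $\mathcal F_1$ or $\mathcal H_0$, then
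$$|\mathcal G|\le\max\{\kappa,h_1,f_2,\dots,f_d\}.$$
The bound is attained, and only by copies of $\mathcal K,\mathcal H_1,\mathcal F_2,\dots,\mathcal F_d$. If $n\ge(t+2)(k+3)$, then $\mathcal K$ is the unique extremal family up to isomorphism.

So the question of Wen and Lv has a positive answer for $k\ge t+4$, with $C=3$. For $k=t+3$ the bound $\kappa$ is false; see (3) below.

### Method

We apply two operations to an extremal family: shifting, and the exchange underlying the generating set method of [2]. Either may produce a subfamily of a Frankl family. We show that whenever this happens, the original family is bounded in size by one of a three-parameter list of explicit families. We then optimize over that list.

The idea of stopping one shift before a family becomes trivial is from Frankl and Füredi [9]. Lemma 8 uses the fragment argument of Wang and Zhang [15].

## 2. Preliminaries

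Call a family *non-Frankl* if it is $t$-intersecting and lies in no Frankl family. Two $k$-sets *conflict* if they share fewer than $t$ points. We write $F-x+y$ for $(F\setminus\{x\})\cup\{y\}$.

**Duality.** Complementation turns $t$-intersecting families of $k$-sets into $s$-intersecting families of $(n-k)$-sets. It fixes $d$, exchanges $t$ with $s$ and $r$ with $q$, and replaces $\theta$ by $d+1-\theta$. It preserves the class of Frankl families and the class of copies of the $\mathcal H_r$.

**Shifting.** The shift $S_{ij}$ replaces each $F\in\mathcal G$ with $j\in F$ and $i\notin F$ by $F-j+i$, unless that set is already in $\mathcal G$. It preserves size, inclusion, $t$-intersection and cross-intersection. A family is *shifted* if it is fixed by all $S_{ij}$ with $i<j$. We use three facts.

**(S1)** A shifted family contained in a copy $\pi\mathcal E$ of a shifted family $\mathcal E$ is contained in $\mathcal E$.

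Indeed, if $i<j$ and $\pi^{-1}(i)>\pi^{-1}(j)$, then $S_{ij}(\pi\mathcal E)=(i\,j)\pi\mathcal E$. So a sequence of such shifts carries $\pi\mathcal E$ to $\mathcal E$.

**(S2)** A shifted $t$-intersecting family is non-Frankl if and only if it contains $A_0,\dots,A_d$.

This follows from (S1), since every set outside $\mathcal F_r$ shifts to $A_r$.

**(S3)** Every $\mathcal H_r$ is non-Frankl, and $\mathcal F_r$ lies in no copy of $\mathcal F_i$ for $i\ne r$. If $d\ge3$, then $\mathcal K$ is non-Frankl, and none of $\mathcal K$, $\mathcal H_r$, $\mathcal F_r$ with $r\ge1$ lies in a copy of $\mathcal H_0$.

All these families are shifted. For $\mathcal H_r$, note that the deleted sets are the $F\in\mathcal F_r$ with $|F\cap[t+r-1]|<t$ and $|F\cap[k+r+1]|\le t+r$. We have $A_i\in\mathcal F_r$ for $i\ne r$. Any two of the $A_i$ therefore lie in a common Frankl family, so $\mathcal H_r$ contains all of them. So does $\mathcal K$ when $d\ge3$. Similarly, the set
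$$A'=[k+2]\setminus\{t,k+1\}$$
belongs to $\mathcal K$ and to $\mathcal F_r$ and $\mathcal H_r$ for $r\ge1$, but not to $\mathcal H_0$. Now apply (S1) and (S2).

**Quoted results.** Let $\partial_b\mathcal J$ be the family of $b$-sets contained in members of $\mathcal J$.

- **Kruskal–Katona, in Lovász's form [14].** If $\mathcal J$ is $e$-uniform and $|\mathcal J|=\binom xe$ for a real $x\ge e$, then $|\partial_b\mathcal J|\ge\binom xb$ for $b\le e$.
- **Katona [13].** If $\mathcal J$ is $e$-uniform and $t$-intersecting, and $e-t\le b\le e$, then $|\partial_b\mathcal J|\ge|\mathcal J|\binom{2e-t}b/\binom{2e-t}e$.
- **Han–Kohayakawa [11].** Let $\mathcal J$ be an intersecting family of $a$-subsets of a $b$-set, with $a\ge3$ and $b>2a$, in which every point is missed by at least two members. If $a=3$, assume also that $\mathcal J$ lies in no *triangle family* $\{F:|F\cap S|\ge2\}$ with $|S|=3$. Then
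$$|\mathcal J|\le\binom{b-1}{a-1}-\binom{b-a-1}{a-1}-\binom{b-a-2}{a-2}+2.$$
If $a\ge5$ and equality holds, then some point is missed by exactly two members.

For $\mathcal C\subseteq\binom{[M]}a$, let $\Gamma_b\mathcal C$ be the family of $b$-subsets of $[M]$ disjoint from some member of $\mathcal C$.

**Lemma 4.** Let $b\ge1$, $M>a+b$ and $\alpha,\beta>0$. Put $g(w)=\alpha\binom{M-w}{a-w}-\beta\binom{M-w}b$. If $2\le|\mathcal C|\le\binom{M-v}{a-v}$, then $\alpha|\mathcal C|-\beta|\Gamma_b\mathcal C|$ is less than $g(a)$ or is at most $g(v)$.

*Proof.* Put $e=M-a>b$ and write $|\mathcal C|=\binom xe$ with $e<x\le M-v$. By Kruskal–Katona applied to the complements, the quantity is at most $\phi(x)=\alpha\binom xe-\beta\binom xb$.

Write $\binom xe=\binom xb\psi(x)$. On $[e,\infty)$, the polynomial $\psi$ has a positive, non-decreasing derivative. The ratio of the derivatives of $\binom xe$ and $\binom xb$ is
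$$\psi(x)+\psi'(x)\Big/\sum_{i=0}^{b-1}\frac1{x-i},$$
which is strictly increasing. So $\phi$ first strictly decreases and then strictly increases, where either phase may be empty. Hence $\phi(x)<\phi(e)=g(a)$ or $\phi(x)\le\phi(M-v)=g(v)$. ∎

## 3. Perturbed Frankl families

Fix a centre $C$ of size $t+2r$. For a $k$-set $F$, put $Z_F=F\triangle C$ and define its *height* $\eta(F)=t+r-|F\cap C|$. Then $Z_F$ has $r+\eta(F)$ points in $C$ and $q+\eta(F)$ points among the $s+2q$ points outside $C$. The family $\mathcal F(C)$ consists of the sets of height at most $0$, which are those with $|Z_F|\le d$. Two sets conflict exactly when $|F\triangle G|>2d$, so
$$F\text{ and }G\text{ conflict}\iff|Z_F\cap Z_G|<\eta(F)+\eta(G).\tag{1}$$

Let $W$ have $v\le r+1$ points in $C$ and $u\le q+1$ points outside $C$. Define
$$\mathcal P(C,W)=\{F:\eta(F)<0\}\cup\{F:\eta(F)=0,\ Z_F\cap W\ne\emptyset\}\cup\{F:\eta(F)=1,\ Z_F\supseteq W\}.$$
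We say that this family has *type* $(r,v,u)$. Those with $v=0$ are essentially the examples in [4, 5]. Its size is
$$p_r(v,u)=f_r+\binom{t+2r-v}{r+1-v}\binom{s+2q-u}{q+1-u}-\binom{t+2r-v}r\binom{s+2q-u}q.\tag{2}$$
By (1), it is $t$-intersecting when $|W|\ge2$. If $|W|=2$, it equals $\mathcal F(C\triangle W)$. In particular, $f_{r+1}=p_r(0,2)$.

Put $\hat x=x+1$ for $x\ge1$, and $\hat0=0$. A type, or a family of that type, is *admissible* if
$$v\le\hat r,\qquad u\le\hat q,\qquad u+v\ge3.$$
The families of type $(r,\hat r,\hat q)$ are the copies of $\mathcal H_r$.

With $N=n-k-2=s+d-2$, we also have
$$\kappa=f_0-\binom Nd-2\binom N{d-1}+2t,\qquad\kappa-p_0(0,d)=\binom N{d-2}-tN.\tag{3}$$
For $d=3$ the last difference is negative. The shifted family $\mathcal P([t],[t+1,k])$ then contains $A_0,A_1,A'$ and is larger than $\mathcal K$, which explains the restriction in Theorem 3.

**Lemma 5.** The following statements and their duals hold.

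(a) If $1\le u\le q$, then $p_r(v,u)<\max\{p_r(v,u-1),p_r(v,u+1)\}$.

(b) If $q\ge2$, the types $(r,0,3)$ and $(r+1,2,1)$ describe the same families. If $r\ge2$, then $p_r(2,1)=p_r(3,1)$. If $d\ge3$, then $2p_1(2,1)=p_0(0,4)+p_1(2,2)$.

(c) If $q\ge2$ and $\frac{t-1}{r+1}\ge\frac s{q-1}$, then $p_r(0,q+1)<h_{r+1}$.

(d) If $r\ge1$, $q\ge3$ and $\frac{t-1}{r+1}<\frac s{q-1}$, then $p_r(0,q+1)<p_r(1,q+1)$.

*Proof.* Put $M=t+2r$.

(a) For $0\le u\le q$,
$$p_r(v,u)-p_r(v,u+1)=\binom{M-v}{r+1-v}\binom{s+2q-u-1}{q+1-u}-\binom{M-v}r\binom{s+2q-u-1}{q-1}.\tag{4}$$
As a function of $u$, the ratio of the first term to the second is a constant times $(s+q-u)!/(q+1-u)!$. This strictly decreases because $s\ge2$. So $p_r(v,u-1)\le p_r(v,u)$ implies $p_r(v,u)<p_r(v,u+1)$.

(b) If $|W|=3$, then $\mathcal P(C,W)$ consists of the $k$-sets within Hamming distance $d-1$ of some $C\triangle S$ with $S\subseteq W$ of odd size. It is therefore unchanged when two points of $W\setminus C$ are added to $C$. The second assertion follows from (2) and Pascal's rule. For the third, (4) gives
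$$p_0(0,3)-p_0(0,4)=t\binom{s+2d-4}{d-2}-\binom{s+2d-4}{d-1}=p_1(2,2)-p_1(2,1).$$

(c) Use $f_{r+1}=p_r(0,2)$, $\binom{t+r}{r+1}\le\binom M{r+1}$ and $\binom{s+q-2}{q-1}+1\le\binom{s+q-1}{q-1}$. These give
$$\begin{aligned}h_{r+1}-p_r(0,q+1)&>\binom M{r+1}\left[\binom{s+2q-2}{q-1}-\binom{s+q-1}{q-1}\right]-\binom Mr\left[\binom{s+2q-2}q-\binom{s+q-1}q\right]\\&=\binom Mr\sum_{i=s+q-1}^{s+2q-3}\binom i{q-2}\left(\frac{t+r}{r+1}-\frac{i-q+2}{q-1}\right)\ge0.\end{aligned}$$

(d) By the dual of (4), the difference $p_r(0,q+1)-p_r(1,q+1)$ has the sign of
$$\Big(1+\frac{t-1}{r+1}\Big)\Big(1+\frac{t-1}r\Big)-\binom{s+q-1}q.$$
The binomial coefficient is at least $\binom{s+2}3$, and $\frac{t-1}{r+1}<\frac s2$. If $s\ge3$, the product is less than $(1+\frac s2)(1+s)\le\binom{s+2}3$. If $s=2$, then $t-1\le r$, so the product is less than $4=\binom43$. ∎

If $h_0\ge f_0$, then $t\ge D_0\ge s+d-1$, and (c) gives $h_0<h_1$. Together with duality, this shows that
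$$h_r<f_r\ \ (0<r<d),\qquad h_0<\max\{f_0,h_1\},\qquad h_d<\max\{f_d,h_{d-1}\}.\tag{5}$$

We prove Theorems 1 and 3 together, in two settings.

- **Setting I.** There is no further assumption, and all admissible types are *allowed*.
- **Setting II.** Assume $d\ge4$ and $s>(t-1)(d-1)$. All admissible types are *allowed* except $(0,0,d+1)$, the type of $\mathcal H_0$.

In Setting II we have $N\ge t(d-1)\ge\max\{3t,d+2\}$. Hence
$$\theta<2,\qquad\min\Big\{\binom N{d-2},\binom N{d-1}\Big\}\ge\binom N2>tN\ge3t^2,\qquad p_0(0,d)<\kappa.\tag{6}$$

In either setting, let $p^*$ be the largest size of an allowed type.

**Lemma 6.** If $d\ge3$, every allowed type of size $p^*$ has the form $(r,\hat r,\hat q)$, or is $(0,0,d)$ in Setting II. If $d=2$, every admissible family is a copy of some $\mathcal H_r$.

*Proof.* For $d=2$, the only other admissible types are $(1,2,1)$ and $(1,1,2)$, and Lemma 5(b) applies.

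Let $d\ge3$, and suppose that $(r,v,u)$ has size $p^*$ and is not listed. Every comparison type used below, including in the dual arguments, is allowed.

Suppose $u+v\ge4$. By (a) and its dual, $u\in\{0,\hat q\}$ and $v\in\{0,\hat r\}$. Up to duality, the type is then $(r,0,q+1)$ with $r\ge1$ and $q\ge3$. This contradicts (c) or (d).

Suppose $u+v=3$. By (b) and duality we may take $(v,u)=(2,1)$ and $0<r<d$. If $r\ge2$, then $(r,3,1)$ also has size $p^*$. If $r=1$, then $(1,2,2)$ has size $p^*$, by the last identity in (b). Both contradict the previous paragraph. ∎

Call a family **tame** if it lies in an admissible family or has size less than $p^*$.

## 4. Undoing one shift

**Lemma 7.** Let $\mathcal G$ be $t$-intersecting and contained in no copy of $\mathcal F_0$ or $\mathcal H_0$.

(a) Every $t$-set $T$ is contained in at most $\kappa-2t$ members of $\mathcal G$. If equality holds, then $\mathcal G$ lies in a copy of $\mathcal K$.

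(b) If $S_{ij}\mathcal G$ lies in a copy of $\mathcal F_0$ or $\mathcal H_0$, then $|\mathcal G|<h_0$. If also $d\ge3$, then $|\mathcal G|<\kappa$.

(c) If $d\ge4$ and $S_{ij}\mathcal G$ is a copy of $\mathcal K$, then so is $\mathcal G$.

*Proof.* (a) Let $\mathcal W$ be the family of $(d+1)$-sets contained in $F\setminus T$ for some $F\in\mathcal G$. Every member of $\mathcal G$ meets every member of $\mathcal W$. If $|\mathcal W|\le1$, then $\mathcal G$ lies in a copy of $\mathcal F_0$ or $\mathcal H_0$. So there are distinct $W,W'\in\mathcal W$.

The number of $k$-sets that contain $T$ and meet both is
$$f_0-2\binom{N+1}d+\binom{n-t-|W\cup W'|}d\le\kappa-2t.$$
Since $N\ge d$, equality requires $|W\cup W'|=d+2$. Any third $(d+1)$-set outside $T$ is missed by one of these $k$-sets. So equality in (a) forces $\mathcal W=\{W,W'\}$, and then $\mathcal G$ lies in a copy of $\mathcal K$.

(b) Let $T$ be the centre of the copy. Note that
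$$\kappa-t+1=h_0-\binom N{d-1}+1<\min\{h_0,\kappa\}.$$
If some $t$-set is contained in all but at most $t$ members of $\mathcal G$, then $|\mathcal G|\le\kappa-t$ by (a), and we are done. Assume that there is no such $t$-set. Then $i\in T$ and $j\notin T$.

Put $R=T-i$. At most $t-1$ members of $\mathcal G$ fail to contain $R$. The link $\mathcal J=\{F\setminus R:R\subseteq F\in\mathcal G\}$ is an intersecting family of $(d+1)$-sets on $s+2d+1$ points. By our assumption, every point is missed by at least two of its members.

The Han–Kohayakawa theorem gives $|\mathcal J|\le\kappa-2t+2$, and so $|\mathcal G|\le\kappa-t+1$, unless $d=2$ and $\mathcal J$ lies in a triangle family. That family has size $h_0-t+1$. The containment is proper, because shifts of triangle families are triangle families, whereas at most one member of $S_{ij}\mathcal J$ misses $i$. So $|\mathcal G|<h_0$ in this case too.

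(c) Let $T$ correspond to $[t]$ in the copy. By (a), it suffices to find a $t$-set contained in all but at most $2t$ members of $\mathcal G$. The set $T$ works unless $i\in T$ and $j\notin T$. In that case define $R$ and $\mathcal J$ as above. Exactly $2t-2$ members fail to contain $R$, so $|\mathcal J|=\kappa-2t+2$. By the Han–Kohayakawa theorem, some point $z$ is missed by at most two members of $\mathcal J$. Then $R+z$ works. ∎

Now let $0<r<d$. Take disjoint sets $P$ and $Q$ of sizes $t+2r-1$ and $s+2q-1$. Let $\mathcal V$ be the family of sets consisting of $r$ points of $P$ and $q$ points of $Q$. For $\mathcal A,\mathcal B\subseteq\mathcal V$, put
$$\omega(\mathcal A,\mathcal B)=f_r-|\mathcal V|+|\mathcal A|+|\mathcal B|.$$

**Lemma 8.** Let $\mathcal A,\mathcal B\subseteq\mathcal V$ be non-empty and cross-intersecting. If one of them is a singleton, then $\omega\le h_r$. Otherwise
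$$\omega<h_r\quad\text{or}\quad\omega\le\max\{p_r(1,q+1),\,p_r(r+1,1)\}.$$

*Proof.* Each member of $\mathcal V$ is disjoint from exactly $D_r$ members. This proves the first assertion.

For the second, suppose $\omega\ge h_r$. Call a pair *optimal* if it maximizes $\omega$ among non-empty cross-intersecting pairs. By the first assertion, some optimal pair has both sides of size at least $2$. Replace $(\mathcal A,\mathcal B)$ by such a pair with $|\mathcal A|$ least. Then $|\mathcal A|\le|\mathcal B|$. Order $P$ and $Q$, and shift both families so that $\mathcal A$ is shifted inside each part.

Let $\sigma\in\mathrm{Sym}(P)\times\mathrm{Sym}(Q)$ satisfy $|\mathcal A\cap\sigma\mathcal A|\ge2$. We claim that $\sigma\mathcal A=\mathcal A$. The two pairs
$$(\mathcal A\cap\sigma\mathcal A,\ \mathcal B\cup\sigma\mathcal B)\quad\text{and}\quad(\mathcal A\cup\sigma\mathcal A,\ \mathcal B\cap\sigma\mathcal B)$$
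are cross-intersecting, and their values of $\omega$ average to the optimum. If $\mathcal B\cap\sigma\mathcal B$ were empty, the first pair would have total size greater than $2|\mathcal B|\ge|\mathcal A|+|\mathcal B|$, which is impossible. So both pairs are optimal, and the minimality of $|\mathcal A|$ proves the claim.

Let $X_0$ consist of the first $r$ points of $P$. Obtain $X_1$ by replacing its last point with the next point of $P$. Define $Y_0,Y_1\subseteq Q$ in the same way.

Suppose that $\mathcal A$ has more than one trace on each of $P$ and $Q$. By shiftedness it contains $X_0\cup Y_0$, $X_1\cup Y_0$ and $X_0\cup Y_1$. Each adjacent transposition of $P$ or $Q$ fixes two of these sets or swaps two of them, so it preserves $\mathcal A$ by the claim. Then $\mathcal A=\mathcal V$ and $\mathcal B=\emptyset$, a contradiction.

By symmetry, then, $\mathcal A=\{X\cup Y_0:X\in\mathcal C\}$ for some $\mathcal C\subseteq\binom Pr$, and
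$$\omega\le f_r+|\mathcal C|-\binom{s+q-1}q|\Gamma_r\mathcal C|.$$
Lemma 4 with $v=0$ gives $\omega<h_r$ or $\omega\le p_r(1,q+1)$. ∎

**Lemma 9.** Let $0<r<d$ and let $\mathcal G$ be non-Frankl. If $S_{ij}\mathcal G$ lies in a copy of $\mathcal F_r$ or equals a copy of $\mathcal H_r$, then $\mathcal G$ is tame.

*Proof.* Let $C$ be the centre of the copy. By (1):

(∗) If $\mathcal G$ has exactly one member of positive height, and that height is $1$, then $\mathcal G$ lies in a copy of $\mathcal H_r$.

Unless $i\in C$ and $j\notin C$, the shift lowers no height, and (∗) applies. So assume $i\in C$ and $j\notin C$. Put $C'=C-i+j$, $P=C-i$ and $Q=[n]\setminus(C+j)$. Then
$$\mathcal F(C)\setminus\mathcal F(C')=\{C\triangle Z:Z\in\mathcal V\},\qquad\mathcal F(C')\setminus\mathcal F(C)=\{C'\triangle Z:Z\in\mathcal V\}.$$
Let $\mathcal A=\{Z\in\mathcal V:C\triangle Z\in\mathcal G\}$ and $\mathcal B=\{Z\in\mathcal V:C'\triangle Z\in\mathcal G\}$. By (1), they are cross-intersecting.

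*Case 1: $S_{ij}\mathcal G\subseteq\mathcal F(C)\cup\mathcal F(C')$.* This union is invariant under $(i\,j)$, so it contains $\mathcal G$. Hence $|\mathcal G|\le\omega(\mathcal A,\mathcal B)$. Both families are non-empty, as $\mathcal G$ is non-Frankl. If one is a singleton, apply (∗) with centre $C$ or $C'$. Otherwise, for $d\ge3$, Lemmas 8 and 6 give $|\mathcal G|<p^*$.

For $d=2$, the families $\mathcal A$ and $\mathcal B$ each consist of at least two edges of a bipartite graph. If $\mathcal A$ has two disjoint edges, then $|\mathcal A|=|\mathcal B|=2$ and $\omega<h_1$. Otherwise all edges of $\mathcal A\cup\mathcal B$ share a point $z$, and $\mathcal G\subseteq\mathcal P(C,\{i,j,z\})$.

*Case 2: $S_{ij}\mathcal G=\mathcal P(C,W)$ has type $(r,r+1,q+1)$, and $\{i,j\}\not\subseteq W$.* This is the only remaining case. Here $\mathcal A\cup\mathcal B=\{Z\in\mathcal V:Z\cap W\ne\emptyset\}$. If $i\notin W$, the number of members of $\mathcal V$ that miss $W$ is at most
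$$\binom{t+r-2}r\binom{s+q-1}q\le D_r-2.$$
The bound $D_r-2$ holds symmetrically if $j\notin W$. Thus $\omega>h_r=|\mathcal G|$. If $\mathcal A$ and $\mathcal B$ are both non-empty, Lemma 8 gives $|\mathcal G|<\omega\le p^*$.

Otherwise we may assume $\mathcal B=\emptyset$, because applying $(i\,j)$ to $\mathcal G$ does not change $S_{ij}\mathcal G$. Then $\mathcal G$ has exactly one member of positive height, namely $C\triangle W$ or its image under $(i\,j)$. These two sets differ only if $i,j\notin W$. In that case the image is $C\triangle(W+i+j)$, which has height $2$. By (1), it conflicts with $C\triangle Z$ for any $Z\in\mathcal A$ with $|Z\cap W|=1$. Such a $Z$ exists, since $|P\setminus W|\ge r$ and $|Q\setminus W|\ge q$. So the member is $C\triangle W$, and (∗) applies. ∎

## 5. Shifted families

The next lemma is the exchange argument of [2], in a form that records which sets are deleted.

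**Lemma 10.** Let $\mathcal G$ be shifted and non-Frankl. Let $m$ be the largest index such that $\mathcal G$ is not invariant under the transposition $(m\ \,m+1)$. Suppose that $m$ is not of the form $t+2\rho$ with $\rho$ an integer and $0\le\rho\le\theta$. Then there is $\mathcal R\subseteq\mathcal G$ such that:

(a) $\mathcal G\setminus\mathcal R$ is shifted and lies in a $t$-intersecting family larger than $\mathcal G$;

(b) all members of $\mathcal R$ contain $m$, and they all miss the same positive number of points of $[m]$.

*Proof.* For $E\subseteq[m-1]$, let $E^+$ and $E^-$ be the families of $k$-sets whose traces on $[m]$ are $E+m$ and $E$, respectively. Since $\mathcal G$ is invariant under permutations of $[m+1,n]$, each of these lies in $\mathcal G$ or is disjoint from it.

Call $E$ *critical* if both families are non-empty, $E^+\subseteq\mathcal G$ and $E^-\cap\mathcal G=\emptyset$. Critical sets exist by the choice of $m$ and shiftedness. Let $c_j$ be the number of critical $j$-sets, and let $\mathcal R_j$ be the union of their families $E^+$. We shall take $\mathcal R=\mathcal R_j$ for some $j$.

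The set $[m-1]$ is not critical. If it were, shiftedness would force $\mathcal G$ to consist of all $k$-sets containing $[m]$. That family lies in a star if $m\ge t$, and is not $t$-intersecting if $m<t$. This proves (b).

To see that $\mathcal G\setminus\mathcal R_j$ is shifted, suppose that $F\in E^+\subseteq\mathcal R_j$ arises from $F_1\in\mathcal G$ by replacing $x+1$ with $x$. Then $x\ne m-1$ as $m\in F$, and $x\ne m$ as $E$ is critical. If $x>m$, then $F_1\in E^+$. If $x<m-1$, then $E_1=F_1\cap[m-1]$ is critical, since members of $E_1^-$ shift into $E^-$. In both cases $F_1\in\mathcal R_j$, as required.

Call critical sets $E,E'$ *linked* if $E\cup E'=[m-1]$ and $|E\cap E'|=t-1$. Linked sets satisfy $|E|+|E'|=m+t-2$.

*Claim. If $E$ is critical and $G\in E^-$ conflicts with $F\in\mathcal G$, then $F\in(E')^+$ for a critical $E'$ linked to $E$.*

For each $y$ in the non-empty set $G\setminus[m]$, we have $G-y+m\in\mathcal G$. This forces $m\in F$, $y\notin F$ and $|F\cap G|=t-1$. So $E'=F\cap[m-1]$ satisfies $|E\cap E'|=t-1$. If some $x\in[m-1]$ were outside $E\cup E'$, then $G-y+x\in\mathcal G$ would conflict with $F$. Finally, $F-m+y$ conflicts with $G-y+m$, so $E'$ is critical. This proves the claim.

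If $E,E'$ are critical and $G\in E^-$ conflicts with $G'\in(E')^-$, then $E$ and $E'$ are also linked. To see this, apply the claim to $F=G'-y+m$ with $y\in G'\setminus[m]$.

Let $\mathcal I$ be a collection of critical sets with no linked pair, equal or distinct. Add $E^-$ to $\mathcal G$ for all $E\in\mathcal I$, and delete $(E')^+$ for all $E'$ linked to a member of $\mathcal I$. We have shown that the result is $t$-intersecting. It remains to choose $\mathcal I$ so that the family grows.

Suppose first that $c_i>0$ for some $i$ with $j:=m+t-2-i\ne i$. If $c_j=0$, let $\mathcal I$ consist of the critical $i$-sets; nothing is deleted. Otherwise put $a=k-i$ and $b=k-j$. Then $n-m=a+b+s-2$, so
$$\frac{\binom{n-m}a\binom{n-m}b}{\binom{n-m}{a-1}\binom{n-m}{b-1}}=\frac{(b+s-1)(a+s-1)}{ab}>1.$$
Hence $c_i\binom{n-m}a>c_j\binom{n-m}{b-1}$ or $c_j\binom{n-m}b>c_i\binom{n-m}{a-1}$. In the first case take the critical $i$-sets and $\mathcal R=\mathcal R_j$. The second case is symmetric.

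In the remaining case, all critical sets have size $j=(m+t-2)/2$. Then $m=t+2\rho$ with $\rho=m-1-j\ge0$, so $\rho>\theta$. Some point of $[m-1]$ is missed by at least $\rho c_j/(m-1)$ critical sets. Let $\mathcal I$ consist of those sets; no two are linked. With $a=k-j=d+1-\rho$, the gain is at least
$$|\mathcal I|\binom{n-m+1}a-c_j\binom{n-m}{a-1}\ge c_j\binom{n-m}{a-1}\left(\frac\rho{t-1+2\rho}\cdot\frac{s-1+2a}a-1\right).$$
This is positive, because $\rho>\theta$ means $\rho(s-1)>a(t-1)$. Take $\mathcal R=\mathcal R_j$. ∎

**Lemma 11.** Let $m=t+2r+u$ with $1\le u\le q+1$. Let $\mathcal G$ be shifted, non-Frankl and invariant under permutations of $[m+1,n]$. If every member of $\mathcal G\setminus\mathcal F_r$ misses exactly $r+1$ points of $[m]$, then $\mathcal G$ is tame.

*Proof.* Put $M=t+2r$, $C=[M]$ and $U=[M+1,m]$. Every set outside $\mathcal F_r$ misses at least $r+1$ points of $C$. So there is a non-empty $\mathcal C\subseteq\binom C{r+1}$ such that
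$$\mathcal G\setminus\mathcal F_r=\{F:C\setminus F\in\mathcal C,\ U\subseteq F\}.$$
Let $\mathcal D=\binom Cr\setminus\Gamma_r\mathcal C$. By (1), every $F\in\mathcal G$ of height $0$ that misses $U$ has $C\setminus F\in\mathcal D$. Hence
$$|\mathcal G|\le f_r+\alpha|\mathcal C|-\beta|\Gamma_r\mathcal C|,\qquad\alpha=\binom{s+2q-u}{q+1-u},\quad\beta=\binom{s+2q-u}q.\tag{7}$$
If $u=1$, shifting $m$ into $C$ also shows that $\partial_r\mathcal C\subseteq\mathcal D$.

If $\mathcal D=\emptyset$, then $u\ge2$ and $\mathcal G\subseteq\mathcal P(C,U)$. Since $\mathcal G$ is non-Frankl, $u\ge3$, and $\mathcal G$ is tame. So assume $\mathcal D\ne\emptyset$, which forces $r\ge1$.

If $\mathcal C=\{X\}$, then $\mathcal G$ lies in the admissible family $\mathcal P(C,X\cup U)$ when $q\ge1$, and in $\mathcal P(C,X)$ when $q=0$. So assume $|\mathcal C|\ge2$.

*Case $u\ge3$.* Here $d\ge3$. By (7) and Lemma 4 with $v=0$, either $|\mathcal G|<p_r(r+1,u)$ or $|\mathcal G|\le p_r(0,u)$. By Lemma 6, $|\mathcal G|<p^*$.

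*Case $u=2$.* If $\mathcal D=\{X\}$, then $\mathcal G\subseteq\mathcal P(C\cup U,X\cup U)$, which has the admissible type $(r+1,r+2,0)$. So assume $|\mathcal D|\ge2$. Then $r\ge2$, since two distinct pairs share at most one point. Hence $d\ge3$.

If $|\mathcal C|\le\binom{M-1}r$, Lemma 4 with $v=1$ gives $|\mathcal G|<p_r(r+1,2)$ or $|\mathcal G|\le p_r(1,2)$.

Otherwise Kruskal–Katona gives $|\mathcal D|\le\binom{M-1}{r-1}$. Since $\mathcal C$ is disjoint from $\Gamma_{r+1}\mathcal D$, inequality (7) yields
$$|\mathcal G|\le f_{r+1}+\beta|\mathcal D|-\alpha|\Gamma_{r+1}\mathcal D|.$$
Lemma 4 applied to $\mathcal D$ with $v=1$ gives $|\mathcal G|<p_{r+1}(r+2,0)$ or $|\mathcal G|\le p_{r+1}(3,0)$.

In every alternative, Lemma 6 gives $|\mathcal G|<p^*$.

*Case $u=1$.* Here $\alpha=\beta$. Since $\partial_r\mathcal C\subseteq\mathcal D$, the family $\mathcal C$ is $2$-intersecting. So $r\ge2$, and the complements in $C$ of its members are $t$-intersecting. By Katona's theorem,
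$$|\Gamma_r\mathcal C|\ge|\mathcal C|\binom{M-2}r\Big/\binom{M-2}{r-1},$$
and the ratio of binomial coefficients exceeds $1$. If $|\mathcal C|>\binom{M-2}{r-1}$, then (7) gives $|\mathcal G|\le p_r(2,1)$. Otherwise Lemma 4 applies with $v=2$. Thus
$$|\mathcal G|<p_r(r+1,1)\quad\text{or}\quad|\mathcal G|\le p_r(2,1)=p_r(3,1).$$
If $q\ge1$, Lemma 6 gives $|\mathcal G|<p^*$. If $q=0$, use $p_d(w,1)<p_d(w,0)\le p^*$ for $3\le w\le d+1$. ∎

## 6. Proofs of the main results

Call a family *free* if it is non-Frankl and, in Setting II, lies in no copy of $\mathcal H_0$. The *models* are the copies of $\mathcal H_0,\dots,\mathcal H_d$ in Setting I, and the copies of $\mathcal K,\mathcal H_1,\dots,\mathcal H_d$ in Setting II. Models are free by (S3).

**Proposition 12.** In either setting, every largest free family is a model.

*Proof.* Suppose not, and choose a counterexample $\mathcal G$ minimizing $\sum_{F\in\mathcal G}\sum_{x\in F}x$. It is at least as large as every model, so $|\mathcal G|\ge p^*$ by Lemma 6 and (6).

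If $\mathcal G$ were tame, it would equal a family of allowed type and of size $p^*$. By Lemma 6 and (6), it would then be a model. So $\mathcal G$ is not tame. In particular, it lies in no copy of any $\mathcal H_r$.

*Step 1: $\mathcal G$ is shifted.* Suppose that $S_{ij}\mathcal G\ne\mathcal G$ with $i<j$. By the choice of $\mathcal G$, the family $S_{ij}\mathcal G$ is either not free or a model. Each possibility is contradictory:

- If it lies in a copy of $\mathcal F_0$ or $\mathcal H_0$, Lemma 7(b) makes $\mathcal G$ smaller than a model.
- If it lies in a copy of $\mathcal F_d$ or $\mathcal H_d$, the dual of Lemma 7(b) gives $|\mathcal G|<h_d$.
- If it lies in a copy of $\mathcal F_r$ or is a copy of $\mathcal H_r$, with $0<r<d$, Lemma 9 makes $\mathcal G$ tame.
- If it is a copy of $\mathcal K$ in Setting II, Lemma 7(c) makes $\mathcal G$ a model.

By (S2), $\mathcal G$ now contains $A_0,\dots,A_d$. Define $m$ as in Lemma 10.

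*Step 2: Lemma 10 applies, after dualizing if necessary in Setting I.*

First consider Setting II. The sets $A_0$ and $A_1$ share $t-1$ points in $[t+2]$. They have $d-1$ and $d$ points, respectively, among the other $s+2d-2$ points. If $m\le t+2$, permuting those points would produce a conflict in $\mathcal G$. So $m\ge t+3$, and the lemma applies because $\theta<2$.

In Setting I, let $\ell$ be the smallest index such that $\mathcal G$ is not invariant under $(\ell\ \,\ell+1)$. Taking complements and reversing the order of $[n]$ gives a shifted, non-tame, largest free family for the dual parameters. Its index $m$ is $n-\ell$.

Suppose that Lemma 10 applies to neither family. Then $m=t+2\rho$ and $\ell=t+2\rho'$ for integers $\rho,\rho'\in[0,d]$ with $\rho\le\theta\le\rho'+1$. Put $r=\max\{\rho-1,0\}<d$. Then $\mathcal G$ is invariant under permutations of $[t+2r]$ and of $[t+2r+3,n]$.

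In the three intervals $[t+2r]$, $\{t+2r+1,t+2r+2\}$ and $[t+2r+3,n]$, the set $A_r$ has $t+r-1$, $2$ and $q-1$ points. The set $A_{r+1}$ has $t+r$, $0$ and $q$ points. So one of these permutations carries $A_r$ to a set meeting $A_{r+1}$ in only $t-1$ points, a contradiction. Replacing $\mathcal G$ by its dual if necessary completes Step 2.

*Step 3: the contradiction.* Take $\mathcal R$ from Lemma 10. The larger family given there is not free. By (S1), $\mathcal G\setminus\mathcal R$ therefore lies in some $\mathcal F_r$ or, in Setting II, in $\mathcal H_0$.

Suppose that $\mathcal G\setminus\mathcal R\subseteq\mathcal F_r$. Then $A_r\in\mathcal R$, so $m\in A_r$ and $[m]\not\subseteq A_r$. Hence $m=t+2r+u$ with $1\le u\le q+1$, and every member of $\mathcal R$ misses exactly $r+1$ points of $[m]$. Lemma 11 makes $\mathcal G$ tame, a contradiction.

Now suppose that we are in Setting II and $\mathcal G\setminus\mathcal R\subseteq\mathcal H_0$. Since $A_0\in\mathcal G$, we have $\mathcal G\cap\mathcal F_0\subseteq\mathcal H_0$. As $\mathcal G\not\subseteq\mathcal H_0$, some member of $\mathcal G$ neither contains $[t]$ nor lies in $[k+1]$. This member shifts to $A'$, so $A'\in\mathcal R$. Therefore $m\le k$ or $m=k+2$.

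If $m\le k$, every member of $\mathcal G\setminus\mathcal F_0$ misses exactly one point of $[m]$. Lemma 11 with $r=0$ again makes $\mathcal G$ tame.

If $m=k+2$, every member of $\mathcal G\setminus\mathcal F_0$ lies in $[k+2]$. Define $\mathcal W$ as in the proof of Lemma 7(a), with $T=[t]$. It consists of $c\ge2$ of the $(d+1)$-subsets of $[t+1,k+2]$. If $c=2$, then $\mathcal G$ lies in a copy of $\mathcal K$, and so is a model. If $c\ge3$, count the members missing zero, one and two points of $[t]$. By (3) and (6),
$$|\mathcal G|\le f_0-\binom Nd-c\binom N{d-1}+ct+\binom t2<\kappa.$$
Both conclusions are contradictions. ∎

**Proof of Theorem 1.** This is Proposition 12 in Setting I. ∎

**Proof of Corollary 2.** The upper bound follows from Theorem 1 and (5). The listed families lie in no maximum family, by (S3). The last sentence follows because $f_r$ is unimodal. ∎

**Proof of Theorem 3.** By (S3), the listed families satisfy the hypothesis. For the upper bound we may assume that $\mathcal G$ is non-Frankl.

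If $s>(t-1)(d-1)$, apply Proposition 12 in Setting II. Otherwise $h_0<h_1$ by Lemma 5(c), and we apply Theorem 1. In both cases $|\mathcal G|\le\max\{\kappa,h_1,\dots,h_d\}$, with equality only for copies of the corresponding families. By (5), $h_r<\max\{f_2,\dots,f_d\}$ for $r\ge2$. This proves the bound and its equality cases.

Now let $n\ge(t+2)(k+3)$ and put $L=n-t$. Since $\theta\le1$, we have $f_2>\dots>f_d$. It remains to show that $\kappa>h_1$ and $\kappa>f_2$.

Pascal's rule gives
$$\kappa>1+\binom Ld-\binom{L-d}d=1+\sum_{i=1}^d\binom{L-i}{d-1},$$
$$h_1=1+\binom{L-1}{d-1}+\binom{L-2}{d-1}+t\sum_{i=3}^{d+2}\binom{L-i}{d-2}.$$
As $L-2d+2\ge t(d+2)\ge td(d-1)/(d-2)$, we get
$$t\sum_{i=3}^{d+2}\binom{L-i}{d-2}\le\frac{td}{d-2}\sum_{i=3}^d\binom{L-i}{d-2}\le\sum_{i=3}^d\binom{L-i}{d-1}.$$
Thus $h_1<\kappa$.

Finally, $\binom{L-d}d/\binom Ld\le(1-d/L)^d\le(1+d^2/L)^{-1}$. So
$$\kappa>\frac{d^2}{L+d^2}\binom Ld,\qquad\text{while}\qquad f_2\le\binom{t+4}2\binom{L-2}{d-2}\le\frac{(t+2)^2d^2}{L^2}\binom Ld.$$
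Since $L\ge(t+2)^2+d(t+2)$, we have $L^2\ge(t+2)^2(L+d^2)$. Hence $f_2<\kappa$. ∎
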